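\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\F{{\mathbb F}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\begin{document}

\title{Incomplete Gauss sums with a saving of order $1/k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an incomplete Gauss sum of degree $k$ and length $N=q^{1/m}$, $1\le m\le k-1$, modulo a prime $q$ is $O(N^{1-1/(4^{m+1}k)})$. For an arbitrary modulus and $k>3m$ we obtain $O(N^{1-c(m)/k})$, and here the order $1/k$ is best possible. The bound of Kerr and the bound from Vinogradov's mean value theorem save a power of order $1/k^2$. Our main tool is an incidence bound for Hilbert functions, which forces the set of polynomials with a large exponential sum to grow.
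\end{abstract}
\maketitle

\section{Introduction}
Let $f\in\Z[X]$ be a polynomial of degree $k$ whose leading coefficient $a$ is coprime to $q$. We study the sums
\begin{equation}\label{eq:S}
S=\sum_{M<n\le M+N}e_q(f(n)),
\end{equation}
where $e(z)=e^{2\pi iz}$ and $e_q(z)=e(z/q)$. For $f=aX^k$ these are the incomplete Gauss sums, which occur on the minor arcs in Waring's problem~\cite{Va}. One looks for bounds $|S|\le N^{1-\rho+o(1)}$, and the central question is how quickly $\rho$ decays with $k$.

A conjecture of Montgomery~\cite[Chapter~3]{Mon} would allow $\rho=1/k$ whenever $N\le q\le N^{k-1}$. In this range the optimal form of Vinogradov's mean value theorem, due to Bourgain, Demeter and Guth~\cite{BDG} and Wooley~\cite{Wo}, gives
\begin{equation}\label{eq:weyl}
|S|\le N^{1-1/k(k-1)+o(1)}
\end{equation}
for $k\ge3$, see~\cite[Theorem~5]{Bo}. This remains true if $f/q$ is replaced by any real polynomial of degree $k$ with leading coefficient within $q^{-2}$ of $a/q$. Hu~\cite{Hu} has recently sharpened the corresponding bound for $N^{k-1}<q<N^k$.

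For prime $q\ge N$ the Weil bound gives
\begin{equation}\label{eq:weil}
S\ll q^{1/2}\log q,
\end{equation}
which is trivial for $N\le q^{1/2}$. For prime $q$, $f=aX^k$ and $N\le q^{1/2+1/(k^{1/2}+1)}$, Kerr~\cite{Ke} proved
\begin{equation}\label{eq:kerr}
|S|\le\left(\frac{q^{1/(k-2)^{1/2}}}{N}\right)^{2/k(k+1)}Nq^{o(1)},
\end{equation}
which at best doubles the saving in~\eqref{eq:weyl}. He uses a bound for the number $J_{r,k}(V;q)$ of solutions to
$$v_1^j+\dots+v_r^j\equiv v_{r+1}^j+\dots+v_{2r}^j \pmod q,\qquad j=1,\dots,k,$$
with $1\le v_i\le V$. That bound is deduced from Vinogradov's mean value theorem, so it needs $r\ge k(k+1)/2$. However, if $q\le V^m$ then the left side takes at most $V^{mk}$ values, and one expects $O(mk)$ variables to be enough. See~\cite{Le2} for the same system over arbitrary sets in fields of fixed characteristic.

In this paper we reach the order $1/k$ whenever $N$ is at least a fixed power of $q$. As in the work of Bourgain, Glibichuk and Konyagin~\cite{BGK} on subgroups, we show that one large sum generates more large sums than a mean value allows. We need their number to grow by a factor $N^{ck}$ at each step, and we achieve this by measuring sets with their Hilbert functions. The incidence bound behind this growth (Lemma~\ref{lem:inc}) uses interpolation with a slope variable of small degree. We take that idea from the hidden derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} and from Lewko's proof~\cite{Le1} of the Szemer\'edi--Trotter theorem over arbitrary fields; see also Miao and Xie~\cite{MX}.

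\section{Main Results}
Unless stated otherwise, implied constants depend only on $k$. We begin with prime moduli.

\begin{theorem}\label{thm:prime}
Let $k\ge3$, let $q$ be prime and let $f\in\Z[X]$ have degree $k$ and leading coefficient coprime to $q$. Let $M$ and $N$ be integers with $2\le N\le q\le N^{k-1}$, and put $m=\log q/\log N$. Then
$$\sum_{M<n\le M+N}e_q(f(n))\ll N^{1-1/(4^{m+1}k)}.$$
\end{theorem}

For example, the saving at $N=q^{1/2}$ is $1/(64k)$. Theorem~\ref{thm:prime} improves on~\eqref{eq:weyl} and~\eqref{eq:kerr} whenever $k\ge 8\cdot4^m$, and for fixed $m$ it multiplies their savings by a factor of order $k$.

At the cost of an inexplicit constant we can remove the assumption that $q$ is prime, and also perturb the phase.

\begin{theorem}\label{thm:all}
For each integer $m\ge1$ there is $c(m)>0$ with the following property. Let $k>3m$ and let $q,M,N$ be any integers with $1\le N\le q\le N^m$. Let $f\in\Z[X]$ have degree $k$ and leading coefficient coprime to $q$, and let $g\in\R[X]$ have degree at most $k$ and satisfy $|g|\le N^m$ on $[M,M+N]$. Then
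$$\sum_{M<n\le M+N}e\left(\frac{f(n)}{q}+g(n)\right)\ll N^{1-c(m)/k}.$$
\end{theorem}

The order $1/k$ in Theorem~\ref{thm:all} is optimal for every $m$. Indeed, take $q=p^k$ with $p$ prime and $N=\lceil q^{1/m}\rceil$. The average of $\sum_{n\le N}e_q(an^k)$ over reduced residues $a$ is $\lfloor N/p\rfloor\gg N^{1-m/k}$.

The method also shows that $O(k)$ variables bring $J_{r,k}(V;q)$ close to its trivial lower bound $V^{2r}q^{-k}$.

\begin{theorem}\label{thm:mean}
For each integer $m\ge1$ and each $\eps>0$ there is $C$ such that, if $k\ge C$, $r\ge Ck$ and all prime factors of $q\le V^m$ exceed $2V$, then
$$J_{r,k}(V;q)\ll_{k,m,\eps}V^{2r+\eps k}q^{-k}.$$
\end{theorem}

One would like a saving $c/k$ with $c$ absolute in the whole range $N\le q\le N^{k-1}$. We do not prove this. In particular, Theorem~\ref{thm:prime} gives nothing new when $k<4^{m+1}$.

\section{Preliminary results}
Let $\cP_q$ be the additive group of polynomials over $\Z/q\Z$ of degree at most $k$, taken modulo constants. We identify it with $(\Z/q\Z)^k$ and write $\cP_{q,j}$ for the subgroup of polynomials of degree at most $j$. The shifts $T_xF(X)=F(X+x)$ are automorphisms of $\cP_q$.

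\subsection{Hilbert functions}
Let $K$ be an algebraically closed field and give the variables $t_1,\dots,t_n$ weights in $(0,1]$. Let $U_s\subseteq K[t_1,\dots,t_n]$ be the span of the monomials of weight at most $s$, and put $U=U_1$. For an ideal $I$ let $h_I(s)=\dim U_s/(U_s\cap I)$.

Order monomials by weight, breaking ties lexicographically. Then $h_I(s)$ counts the monomials of weight at most $s$ which are not leading monomials of $I$. These are closed under taking divisors, so the map $\alpha\mapsto\lfloor\alpha/j\rfloor$ on exponents shows that
\begin{equation}\label{eq:doubling}
h_I(js)\le j^nh_I(s),\qquad j=1,2,\dots.
\end{equation}
For $A\subseteq K^n$ let $\chi_A(D)$ be the dimension of the space of functions on $A$ given by polynomials of degree at most $D$. This is a special case of $h_I$. Clearly $\chi_A(D)\le\#A$ and $\chi_A(D)\le(D+1)^n$.

For an irreducible variety $Z\subseteq K^n$ of dimension $d$, let $\deg_UZ$ be its degree in the projective embedding given by $U$. If $U^j$ is the span of the $j$-fold products of elements of $U$, then $\dim U^j|_Z\sim(\deg_UZ)j^d/d!$ as $j\to\infty$. The degree of an irreducible variety exceeds its codimension in its linear span~\cite[Corollary~18.12]{Ha}, so
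\begin{equation}\label{eq:mindeg}
\dim U|_Z\le\deg_UZ+d\le(n+1)\deg_UZ.
\end{equation}
We need a converse, of the type proved by Chardin and Philippon~\cite{CP}. We derive it from the Bezoutian duality of Scheja and Storch~\cite{SS}. If $Z$ is an irreducible component of the zero set $V(I)$, let $\mu_Z(I)$ be the length of $K[t_1,\dots,t_n]/I$ localised at $Z$.

\begin{lemma}\label{lem:bezout}
If $s\ge1$ and $I$ is generated by elements of $U_s$, then
$$\sum_Z\mu_Z(I)\deg_UZ\le(n+1)n^nh_I(s),$$
where $Z$ runs over the irreducible components of $V(I)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:doubling} it is enough to show that the components of a given dimension $d$ contribute at most $h_I(ns)$. Let $J$ be generated by $I$ and $d$ generic elements of $U$. Each such component $Z$ contains $\deg_UZ$ isolated points $\xi$ of $V(J)$ which lie on no other component. The colength of a parameter ideal is at least its multiplicity, so the associativity formula gives $\dim_K\cO_\xi/J\ge\mu_Z(I)$, see~\cite[\S14]{Ma}. Here $\cO_\xi$ is the local ring of $K^n$ at $\xi$. It therefore suffices to show that $U_{ns}$ maps onto $\prod_\xi\cO_\xi/J$.

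Choose generic $G_1,\dots,G_n\in J\cap U_s$, so that each $\xi$ is an isolated common zero, and put $\Lambda=\prod_\xi\cO_\xi/(G_1,\dots,G_n)$. Write
$$G_i(t)-G_i(u)=\sum_{j=1}^n(t_j-u_j)G_{ij}(t,u),\qquad G_{ij}\in U_s\otimes K[u],$$
and let $\Delta=\det(G_{ij})\in U_{ns}\otimes K[u]$. By Cramer's rule $(t_j-u_j)\Delta=0$ in $\Lambda\otimes\Lambda$. Hence $\lambda\mapsto(1\otimes\lambda)\Delta$ is a $\Lambda$-linear map from the dual space $\Lambda^*$ to $\Lambda$.

Every nonzero submodule of $\Lambda^*$ contains the evaluation at some $\xi$. Its image $\Delta(t,\xi)$ is nonzero, because it generates the socle of the complete intersection $\cO_\xi/(G_1,\dots,G_n)$, see~\cite[Corollary~2.3.10]{BH}. The map is thus injective, and hence surjective. Its image consists of classes of elements of $U_{ns}$, so $U_{ns}$ maps onto $\Lambda$ and onto its quotient $\prod_\xi\cO_\xi/J$.
\end{proof}

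\subsection{An incidence bound}
Let $p>k$ be prime and $K=\overline{\F}_p$. For $G\in\cP_p$ let $z(G)$ be the vector of coefficients of $X^2,\dots,X^k$. Then
\begin{equation}\label{eq:L}
F-T_xG=(F-G)+L(x)z(G),
\end{equation}
where $L(x)$ is a $k\times(k-1)$ matrix of polynomials of degree less than $k$. The matrix $L(x)-L(x')$ is injective over $K(x,x')$, since $T_{x'}G-T_xG$ is nonconstant when $\deg G\ge2$.

Fix real numbers $1\le E\le D$ and put $b=(DE)^{1/2}$. We work in $K^n$, $n=2k$, with coordinates $(x,w,z)\in K\times K^k\times K^{k-1}$. We give $x$ and the $w_j$ weight $1/D$, and the $z_j$ weight $1/E$. For $Y\subseteq K^{2k-1}$ define
$$\Gamma(Y)=\{(x,y+L(x)z,z):x\in K,\ (y,z)\in Y\},\qquad h(Y)=\dim U|_{\Gamma(Y)}.$$
The derivation
$$\partial=\frac{\partial}{\partial x}+\sum_{j=1}^k(L'(x)z)_j\frac{\partial}{\partial w_j}$$
maps $U_s$ into $U_{s+k}$. In the coordinates $(x,y,z)$, where $y=w-L(x)z$, we have $\Gamma(Y)=K\times Y$ and $\partial=\partial/\partial x$, and elements of $U_s$ have degree at most $ksD$ in $x$.

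\begin{lemma}\label{lem:ruled}
For any irreducible variety $Y\subseteq K^{2k-1}$ we have
$$D\chi_Y(b)\ll\deg_U\Gamma(Y).$$
\end{lemma}
\begin{proof}
Let $d=\dim Y$ and $K'=K(x,x')$. Inside $K'\otimes K[Y]$ let $\cW_x$ be the $K'$-span of $1$ and the coordinates of $y+L(x)z$, and put
$$\Phi(s,t)=\dim_{K'}\cW_x^s\cW_{x'}^t.$$
This is the Hilbert function of a standard bigraded algebra. By van der Waerden's theorem~\cite{vdW}, for large $s$ and $t$ it is a polynomial whose homogeneous part $\Phi_0$ of highest degree has nonnegative coefficients.

The space $\cW_x+\cW_{x'}$ consists of all affine forms, so $\chi_Y(s)\le\Phi(s,s)\le\chi_Y(2s)$. Hence $\Phi_0$ has degree $d$ and $\Phi_0(1,1)\ge\deg Y/d!$. Exchanging $x$ and $x'$ shows that $\Phi_0$ is symmetric, so the inequality of arithmetic and geometric means gives
$$\Phi_0(D,E)\ge b^d\Phi_0(1,1)\gg b^d\deg Y\gg\chi_Y(b).$$
The last step is~\eqref{eq:mindeg} for the space of polynomials of degree at most $b$.

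Let $j$ be a large integer. Over $K'$, elements of $\cW_x$ are affine forms in $w$ and elements of $\cW_{x'}$ are affine forms in $w,z$. Hence at least $\Phi(\lfloor jD\rfloor,\lfloor jE\rfloor)$ of the monomials $w^\beta z^\alpha\in U_{2j}$ are linearly independent over $K(x)$ on $\Gamma(Y)$. Multiplying them by $x^i$ for $0\le i\le jD$ gives
$$\dim U_{3j}|_{\Gamma(Y)}\ge(1+o(1))j^{d+1}D\,\Phi_0(D,E).$$
Each power of a single variable in $U_{3j}$ is a product of $6j$ elements of $U$, so $U_{3j}\subseteq U^{6jn}$. The result follows on letting $j\to\infty$.
\end{proof}

The next proof uses a chain of ideals, as in the zero estimates of transcendence theory~\cite{Ph}.

\begin{lemma}\label{lem:lower}
There is $c_0=c_0(k)\in(0,1/k)$ such that, if $D\le c_0p$, then every finite set $P\subseteq K^{2k-1}$ satisfies
$$D\chi_P(b)\ll h(P).$$
\end{lemma}
\begin{proof}
Define integers depending only on $k$ by
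$$s_0=1,\qquad \ell_i=2n(n+1)^2(ns_i)^n,\qquad s_{i+1}=s_i+k\ell_i,$$
and let $c_0=1/(2ks_n)$. For $0\le i\le n$ let $I_i$ be generated by the elements of $U_{s_i}$ which vanish on $\Gamma(P)$. Then $I_i\subseteq I_{i+1}$, and more generally
\begin{equation}\label{eq:chain}
\partial^jI_i\subseteq I_{i+1},\qquad 0\le j\le\ell_i.
\end{equation}
By~\eqref{eq:doubling} for the ideal of $\Gamma(P)$ we have $h_{I_i}(s_i)\le s_i^nh(P)$, so Lemma~\ref{lem:bezout} gives
\begin{equation}\label{eq:components}
\sum_Z\mu_Z(I_i)\deg_UZ\le(n+1)(ns_i)^nh(P).
\end{equation}

Let $\xi\in P$. The largest dimension of a component of $V(I_i)$ containing the curve $\Gamma(\xi)$ lies in $[1,n]$ and does not increase with $i$. Hence for some $i<n$ the sets $V(I_i)$ and $V(I_{i+1})$ have a common component $Z\supseteq\Gamma(\xi)$. Fix such a pair $(i,Z)$ for each $\xi$. Call $\xi$ good if $\mu_Z(I_i)<\ell_i$, and let $P'$ be the set of the other points. By~\eqref{eq:mindeg} and~\eqref{eq:components},
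\begin{equation}\label{eq:half}
h(P')\le\sum_{i<n}\frac{(n+1)^2(ns_i)^n}{\ell_i}h(P)=\frac{h(P)}2.
\end{equation}

Suppose $\xi$ is good. Let $\mathfrak p$ be the ideal of $Z$ and $\mu=\mu_Z(I_i)$, so that $\mu<p$. If $G\in\mathfrak p$, then $HG^\mu\in I_i$ for some $H\notin\mathfrak p$, and~\eqref{eq:chain} gives
$$0\equiv\partial^\mu(HG^\mu)\equiv\mu!\,H(\partial G)^\mu\pmod{\mathfrak p}.$$
Thus $\partial\mathfrak p\subseteq\mathfrak p$. In the coordinates $(x,y,z)$, each generator of $I_i$ has degree at most $ks_iD<p$ in $x$, and all its derivatives in $x$ vanish on $Z$. By Taylor's formula it vanishes on $K\times Y$, where $Y$ is the closure of the projection of $Z$. Since $Z$ is a component of $V(I_i)$, it follows that $Z=\Gamma(Y)$.

These varieties $Y$ cover the good points, so Lemma~\ref{lem:ruled} and~\eqref{eq:components} give
$$D\chi_P(b)\le D\chi_{P'}(b)+O(h(P)).$$
We now repeat the argument with $P'$ in place of $P$. By~\eqref{eq:half} the process ends with the empty set, and the error terms sum to $O(h(P))$.
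\end{proof}

\begin{lemma}\label{lem:inc}
Let $A,B\subseteq\cP_p$, $\cX\subseteq\F_p$, $1\le E\le D\le c_0p$ and $b=(DE)^{1/2}$. Suppose that for all $F,G\in A$ there are at least $D/E$ elements $x\in\cX$ with $F-T_xG\in B$. Then
$$\chi_A(b)^2\ll\frac{bE\,\#\cX}{D}\,\chi_B(D)\chi_A(E).$$
\end{lemma}
\begin{proof}
Let $P=\{(F-G,z(G)):F,G\in A\}$. This is the image of $A\times A$ under a linear map with kernel of dimension one. Hence, by~\eqref{eq:doubling} and Lemma~\ref{lem:lower},
\begin{equation}\label{eq:inc1}
\chi_A(b)^2\le\chi_{A\times A}(2b)\le(2b+1)\chi_P(2b)\ll\frac{b}{D}h(P).
\end{equation}
Consider the space of $Q\in U$ such that $\partial^jQ$ vanishes on $\cX\times B\times z(A)$ for all $0\le j\le kE$. Each $\partial^jQ$ has degree at most $D$ in $w$ and at most $(k+1)E$ in $z$. So the codimension of this space in $U$ is at most
\begin{equation}\label{eq:inc2}
(kE+1)\,\#\cX\,\chi_B(D)\chi_A((k+1)E)\ll E\,\#\cX\,\chi_B(D)\chi_A(E).
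\end{equation}
For such a $Q$ and $(y,z)\in P$, the polynomial $Q(x,y+L(x)z,z)$ has degree at most $kD$ in $x$. By~\eqref{eq:L}, and since $kE<p$, it vanishes to order greater than $kE$ at $D/E$ or more points. It is therefore zero, so $Q$ vanishes on $\Gamma(P)$. Thus~\eqref{eq:inc2} is an upper bound for $h(P)$, and we conclude by~\eqref{eq:inc1}.
\end{proof}

\subsection{Large exponential sums}
For $F\in\cP_q$ define
$$\|F\|_N=\frac1N\max_I\left|\sum_{n\in I}e_q(F(n))\right|,$$
where $I$ runs over subintervals of $[1,N]$, and let
$$\Sigma_q(N,\delta)=\{F\in\cP_q:\|F\|_N\ge\delta\}.$$

\begin{lemma}\label{lem:shift}
For all $F,G\in\cP_q$ we have
$$\sum_{|x|<N}\|F-T_xG\|_N\ge N\|F\|_N\|G\|_N.$$
In particular, if $F,G\in\Sigma_q(N,\delta)$ then $F-T_xG\in\Sigma_q(N,\delta^2/4)$ for at least $\delta^2N/2$ integers $x$ with $|x|<N$.
\end{lemma}
\begin{proof}
For intervals $I,J\subseteq[1,N]$ we have
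$$\sum_{n\in I}\sum_{n'\in J}e_q(F(n)-G(n'))=\sum_{|x|<N}\ \sum_{n\in I\cap(J-x)}e_q(F(n)-G(n+x)),$$
which gives the inequality. For the second claim, each term is at most $1$, and the terms below $\delta^2/4$ contribute at most $\delta^2N/2$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $k\ge2$ and let $p>\max(2N,k)$ be a prime factor of $q$. Suppose that $\|F\|_N\ge2\delta^{1/k}$ and that $p$ does not divide the coefficient $a$ of $X^k$ in $F$. Then the reduction $A$ of $\Sigma_q(N,\delta)$ modulo $p$ satisfies
$$\chi_A(\delta N)\gg(\delta N)^{k-1}.$$
\end{lemma}
\begin{proof}
For integers $|x_1|,\dots,|x_{k-1}|<N$ put $F_{\mathbf x}=F-\sum_iT_{x_i}F$. Repeated use of Lemma~\ref{lem:shift} shows that the average of $\|F_{\mathbf x}\|_N$ is at least $2^{1-k}\|F\|_N^k\ge2\delta$. So $F_{\mathbf x}\in\Sigma_q(N,\delta)$ for a proportion at least $\delta$ of all $\mathbf x$.

Let $\sigma_j=\sum_ix_i^j$. For $1\le j<k$ the coefficient of $X^{k-j}$ in $F_{\mathbf x}$ is $-a\binom kj\sigma_j$ plus an affine function of $\sigma_1,\dots,\sigma_{j-1}$. By Newton's identities these $k-1$ coefficients are algebraically independent modulo $p$. A nonzero polynomial of degree at most $\delta N/k$ in them is thus a nonzero polynomial of degree less than $\delta N$ in $\mathbf x$. By the Schwartz--Zippel lemma it vanishes for a proportion less than $\delta$ of all $\mathbf x$, so it does not vanish on $A$.
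\end{proof}

The following is the classical argument of Mordell~\cite{Mo}.

\begin{lemma}\label{lem:mordell}
Let $p>\max(N,k)$ be prime and $0\le j\le k$. Each coset of $\cP_{p,j}$ contains at most $j!\,N^2(p/\delta^2N)^j$ elements of $\Sigma_p(N,\delta)$.
\end{lemma}
\begin{proof}
Fix one of the at most $N^2$ intervals $I$. By orthogonality and Newton's identities, the sum of $|\sum_{n\in I}e_p(F(n))|^{2j}$ over the coset is at most $j!\,p^jN^j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:prime}}
If $k<4^{m+1}$ the result follows from~\eqref{eq:weyl}, and if $m\le3/2$ it follows from~\eqref{eq:weil}. We may therefore assume that $k\ge4^{m+1}>32$, that $N$ is large and $q>2N$, and, after translating $f$, that $M=0$. Put $\eta=4^{-m-1}$ and suppose for a contradiction that $\|f\|_N\ge N^{-\eta/k}$.

Let $t=\lfloor2m\rfloor-2$, so that
\begin{equation}\label{eq:t}
m-\frac12<1+\frac t2\le m,\qquad \frac{2^t}{k}\le2^t\eta\le\frac1{16}.
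\end{equation}
Define
$$\delta_0=2^{-k}N^{-\eta},\qquad\delta_{i+1}=\delta_i^2/4,\qquad D_i=\delta_iN^{1+i/2},\qquad A_i=\Sigma_q(N,\delta_i).$$
For $0\le i\le t$ we have $N^{-1/16}\ll\delta_i\le N^{-1/k}$, and so $D_i\le c_0q$. We estimate the ratios
$$\Delta_i=D_i^k/\chi_{A_i}(D_i).$$
Lemma~\ref{lem:dense} gives $\Delta_0\ll N$. For $i<t$ take
$$D=D_{i+1},\qquad E=4N^{(1+i)/2},$$
so that $b=D_i$ and $D/E=\delta_i^2N/16\ge1$. By Lemma~\ref{lem:shift} we may apply Lemma~\ref{lem:inc} with $A=A_i$, $B=A_{i+1}$ and $\cX=\{x:|x|<N\}$. Since $\chi_{A_i}(E)\ll E^k$, we obtain
$$\frac{D_i^{2k}}{\Delta_i^2}\ll\frac{D_i}{\delta_i^2}\cdot\frac{(D_{i+1}E)^k}{\Delta_{i+1}}.$$
As $D_{i+1}E=D_i^2$, this gives $\Delta_{i+1}\ll N^{(3+i)/2}\Delta_i^2$. By induction,
$$\Delta_i\ll N^{3\cdot2^i-2-i/2}.$$
By~\eqref{eq:t} we have $\Delta_t\ll N^{3k/16}$ and $D_t\gg qN^{-9/16}$, and hence
$$\#A_t\ge\chi_{A_t}(D_t)\gg q^kN^{-3k/4}.$$
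On the other hand, Lemma~\ref{lem:mordell} with $j=k$ gives
$$\#A_t\ll q^kN^{2-7k/8}.$$
Since $k>32$, these bounds are incompatible for large $N$.\qed

\section{Proof of Theorem~\ref{thm:mean}}
We deduce both remaining theorems from the following bound for the number of large sums.

\begin{prop}\label{prop:large}
For each integer $m\ge1$ and each $\eps>0$ there is $\eta\in(0,1/4]$ with the following property. If $k\ge1/\eta$, $N\ge N_0(k,m,\eps)$ and all prime factors of $q\le N^m$ exceed $2N$, then
$$\#\Sigma_q(N,N^{-\eta})\le N^{\eps k}.$$
\end{prop}

Theorem~\ref{thm:mean} follows at once. For large $V$, orthogonality gives
$$J_{r,k}(V;q)\le\frac{V^{2r}}{q^k}\sum_{F\in\cP_q}\|F\|_V^{2r}\le\frac{V^{2r}}{q^k}\left(V^{\eps k}+V^{mk-2r\eta}\right),$$
so we may take $C=m/\eta$.

We prove Proposition~\ref{prop:large} by contradiction. In the rest of this section $m$ is fixed, and the other objects run through a sequence along which $k\to\infty$ and $N$ is as large as we please in terms of $k$. In particular, the constants depending on $k$ which occur below lie between $N^{-1/k}$ and $N^{1/k}$. We pass to subsequences freely. We write $\alpha\lessapprox\beta$ if $\alpha\le N^{o(k)}\beta$, uniformly in any auxiliary variables, and $\alpha\approx\beta$ if also $\beta\lessapprox\alpha$. Thus fixed powers of $N$ are negligible.

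For nonempty finite subsets of an abelian group, write $A\sim B$ if $\#(A-B)\lessapprox\min(\#A,\#B)$. We use the following standard facts~\cite[Chapter~2]{TV}.
\begin{enumerate}
\item[(a)] The relation $\sim$ is symmetric and transitive. If $s$ is fixed and $A_1,\dots,A_s\sim A$, then $\#(\pm A_1\pm\dots\pm A_s)\lessapprox\#A$. If $A\sim A$, then $A'\sim A$ for every $A'\subseteq A$ with $\#A'\approx\#A$.
\item[(b)] Suppose that $\#A\approx\#B$ and that some set of size $\lessapprox\#A$ contains $F-G$ for $\gtrapprox(\#A)^2$ pairs $(F,G)\in A\times B$. Then there are $A'\subseteq A$ and $B'\subseteq B$ with $\#A'\approx\#A$ and $A'\sim B'$. If moreover $A\sim A$ and $B\sim B$, then $A\sim B$.
\end{enumerate}
Here (a) follows from the inequalities of Ruzsa and Pl\"unnecke. The first part of (b) is the Balog--Szemer\'edi--Gowers theorem, and the second part then follows from (a).

\begin{lemma}\label{lem:structure}
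Let $p$ be a prime with $N\le p\le N^m$, and let $A\subseteq\cP_p$. Suppose that $A\sim T_xA$ for all $x$ in a set $\cX\subseteq\F_p$ with $\#\cX\ge N^{1/2}$. Then there is $j\le k$ with $p^j\lessapprox\#A$ such that some coset of $\cP_{p,j}$ contains $\gtrapprox\#A$ elements of $A$.
\end{lemma}
\begin{proof}
We first bound a Hilbert function in small degree. Let
$$A_0=A,\qquad A_{i+1}=\bigcup_{x\in\cX}(A_i-T_xA_i).$$
The set $A_i$ is a union of at most $p^{2^i}$ sets $\pm T_{x_1}A\pm\dots\pm T_{x_{2^i}}A$, where each $x_l$ is a sum of at most $i$ elements of $\cX$. By (a) we have $\#A_i\lessapprox\#A$ for each fixed $i$. Put $R=(c_0p)^{1/4m}\le N^{1/4}$. We may assume that the limits
$$\gamma=\lim\frac{\log\#A}{k\log p},\qquad\phi_i(l)=\lim\frac{\log\chi_{A_i}(R^l)}{k\log p}\quad(i\ge0,\ 0\le l\le4m)$$
exist. We have $\phi_i(0)=0$, and $\phi_i(l)\le\phi_{i+1}(l)\le\gamma$ since $A_{i+1}$ contains a translate of $A_i$. Lemma~\ref{lem:inc} with $E=R^{l-1}$ and $D=R^{l+1}$ gives
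$$2\phi_i(l)\le\phi_{i+1}(l+1)+\phi_i(l-1),\qquad 0<l<4m.$$
Hence $\lim_i\phi_i(l)$ is convex in $l$. It vanishes at $0$ and is at most $\gamma$ at $4m$, so
\begin{equation}\label{eq:small}
\phi_1(1)\le\gamma/4m.
\end{equation}

We next find a subspace close to $A$, by the argument used for the joints problem~\cite{GK,KSS,Qu}. Join each $(F,G)\in A\times A$ to the points $(x,F-T_xG)\in\cX\times A_1$. Repeatedly delete pairs with fewer than $\#\cX/2$ neighbours and points with fewer than $(\#A)^2/(2\#A_1)$ neighbours. This removes fewer than all $(\#A)^2\#\cX$ edges, so a nonempty graph remains.

For each remaining point $(x,H)$, consider the span in $\cP_p$ of the shifted derivatives $T_xG'$, where $(F,G)$ runs over its neighbours. Let $s$ be the least dimension of these spans. Choose a linear map $\pi:K^k\to K^s$ such that the image of each of them spans $K^s$.

Suppose that a nonzero polynomial $Q$ of degree at most $R$ vanishes at $\pi(H)$ for every remaining $(x,H)$, and take $Q$ of least degree. For a remaining pair $(F,G)$, the polynomial $Q(\pi(F-T_xG))$ has degree at most $kR<\#\cX/2$ in $x$, so it is zero. Differentiating in $x$ shows that $\nabla Q$ vanishes at each $\pi(H)$. By minimality $\nabla Q=0$, which is impossible since $0<\deg Q<p$. Therefore $\chi_{A_1}(R)\gg R^s$, and~\eqref{eq:small} gives $p^s\lessapprox\#A$.

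Take a point $(x,H)$ whose span has dimension $s$, and let $W$ be the preimage of this span under $G\mapsto T_xG'$. Then $j=\dim W\le s+1$, so $p^j\lessapprox\#A$. Distinct neighbours of $(x,H)$ have distinct $G$, so $\#(A\cap W)\gtrapprox\#A$. By (a) we get $W\sim A$, and so $W\sim T_xW$. In other words,
\begin{equation}\label{eq:W}
\dim(W+T_xW)=j+o(k),\qquad x\in\cX.
\end{equation}

Finally, let $r=j-\dim(W\cap\cP_{p,j})$. The degrees of the nonzero elements of $W$ include $r$ numbers $a_1<\dots<a_r$ greater than $j$, and omit $r$ numbers $b_1<\dots<b_r$ in $[1,j]$. Choose monic $F_i\in W$ of degree $a_i$, and linear forms $\lambda_l$ which vanish on $W+\cP_{p,b_l-1}$ and have $\lambda_l(X^{b_l})=1$. Then
$$\lambda_l(T_xF_i)=\binom{a_i}{b_l}x^{a_i-b_l}+\text{terms of lower degree in }x.$$
Since $b_i\le a_i$ for all $i$, the integer $\det\binom{a_i}{b_l}$ is positive~\cite[Corollary~2]{GV}. It is bounded in terms of $k$, hence nonzero modulo $p$. So $\det(\lambda_l(T_xF_i))$ is a nonzero polynomial in $x$ of degree at most $k^2$, and $\dim(W+T_xW)\ge j+r$ for some $x\in\cX$. By~\eqref{eq:W} we have $r=o(k)$. Since $W$ meets only $p^r\lessapprox1$ cosets of $\cP_{p,j}$, the lemma follows.
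\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
The number $\Omega$ of prime factors of $q$, counted with multiplicity, is at most $m$. We prove the statement for each $\Omega$, and for all $m$ and $\eps$, by induction. The case $\Omega=0$ is trivial. If the statement fails for a given $\Omega\ge1$, then for some $m$ and $\eps$ there is a sequence as above with $1/k\le\eta\to0$ and
$$\#\Sigma_q(N,N^{-\eta})>N^{\eps k}.$$

\emph{Step 1: residue classes.} Let $p\mid q$ be prime, $N^{1/2}\le V\le N$ and $\delta=N^{-o(1)}$. We claim that
\begin{equation}\label{eq:fibre}
\#\{F\in\Sigma_q(V,\delta):F\equiv F_0\bmod p\}\lessapprox1\qquad\text{for all }F_0.
\end{equation}
It is enough to bound the subset $B$ of those $F$ for which a given interval attains $\|F\|_V$. With suitable $|\theta_F|=1$ we have $\delta V\#B\le\sum_n|\sum_{F\in B}\theta_Fe_q(F(n))|$, where $n$ runs over this interval. The Cauchy--Schwarz inequality then gives
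$$\sum_{F,G\in B}\|F-G\|_V\ge\delta^2(\#B)^2.$$
So for some $G$, at least $\delta^2\#B/2$ of the polynomials $(F-G)/p$ lie in $\Sigma_{q/p}(V,\delta^2/2)$. This set has size $\lessapprox1$ by the induction hypothesis, which proves~\eqref{eq:fibre}.

\emph{Step 2: an almost invariant set.} The number of $i\ge0$ with $3^i\eta\le\eta^{1/2}$ tends to infinity, and $\#\cP_q\le N^{mk}$. Replacing $\eta$ by one of these $3^i\eta$, we may assume that
$$\Sigma=\Sigma_q(N,N^{-\eta})\quad\text{and}\quad\Sigma'=\Sigma_q(N,N^{-3\eta})$$
satisfy $\#\Sigma'\approx\#\Sigma$. By Lemma~\ref{lem:shift}, all $F,G\in\Sigma$ have $F-T_xG\in\Sigma'$ for at least $N^{1-2\eta}/2$ integers $|x|<N$. Applying (b) to $\Sigma$ and $T_x\Sigma$ for the most popular $x$, we find $A\subseteq\Sigma$ with $\#A\approx\#\Sigma$ and $A\sim A$.

Let $\cX$ be the set of $|x|<N$ such that $F-T_xG\in\Sigma'$ for a proportion at least $1/N$ of the pairs $F,G\in A$. Then $\#\cX\ge N^{1-2\eta}/2-2\ge N^{1/2}$, and (b) gives
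\begin{equation}\label{eq:invariant}
A\sim T_xA,\qquad x\in\cX.
\end{equation}
Fix a prime $p\mid q$ and let $\bar A$ be the reduction of $A$ modulo $p$. By~\eqref{eq:fibre} we have $\#\bar A\approx\#A$, so $\bar A$ also satisfies~\eqref{eq:invariant}. By Lemma~\ref{lem:structure} we may replace $A$ by a subset of size $\approx\#A$ so that $\bar A$ lies in one coset of $\cP_{p,j}$, where
\begin{equation}\label{eq:full}
p^j\approx\#\bar A\approx\#A\gtrapprox N^{\eps k}.
\end{equation}
By (a), this preserves~\eqref{eq:invariant}.

If $q=p$, then Lemma~\ref{lem:mordell} gives $\#A\lessapprox p^jN^{-j/2}$. With~\eqref{eq:full} this forces $j=o(k)$, which contradicts $p^j\gtrapprox N^{\eps k}$. From now on $q\ne p$.

\emph{Step 3: invariance under $T_p$.} Let $V=\lceil N^{1/2}\rceil$ and $1\le u\le V$, so that $u$ is coprime to $q$. Any subinterval of $[1,N]$ splits into at most $3N/V$ progressions with difference $u$ and at most $V$ terms. By the pigeonhole principle there is a map $\psi_u(X)=uX+c_u$, with $|c_u|\le N$, such that $\|F\circ\psi_u\|_V\ge N^{-\eta}/3$ for $\gtrapprox\#A$ elements $F\in A$. By Lemma~\ref{lem:shift} there is then an integer $x$ such that
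$$F\circ\psi_1-T_x(G\circ\psi_u)\in\Sigma_q(V,N^{-2\eta}/36)$$
for $\gtrapprox(\#A)^2$ pairs $F,G\in A$. Modulo $p$ these differences lie in one coset of $\cP_{p,j}$. By~\eqref{eq:fibre} and~\eqref{eq:full} they take $\lessapprox\#A$ values, so (b) gives $A\circ\psi_1\sim T_x(A\circ\psi_u)$. Hence $A\sim A\circ\psi$ for some affine map $\psi$ with slope $u$.

By (a), the property $A\sim A\circ\psi$ is preserved under a bounded number of inversions and compositions of invertible affine maps modulo $q$. Conjugating the translation by $y$ with a map of slope $u$ gives the translation by $uy$. Take a nonzero $x_0\in\cX$, which is invertible modulo $q$. Expanding $px_0^{-1}\bmod q$ in base $V$, we have
$$p\equiv\sum_{0\le i<2m}u_iV^ix_0\pmod q,\qquad0\le u_i<V.$$
Thus the translation by $p$ is reached from the translation by $x_0$ in $O(m^2)$ operations, and $A\sim T_pA$.

\emph{Step 4: conclusion.} Let $B=\{F-T_pF:F\in A\}$. Its elements vanish modulo $p$, so
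$$\#\bar A\,\#B\le\#(A+B)\le\#(A+A-T_pA)\lessapprox\#A,$$
and hence $\#B\lessapprox1$. If $F=\sum_iF_iX^i$, then the coefficient of $X^{i-1}$ in $T_pF-F$ is
$$p\left(iF_i+\sum_{l>i}\binom l{i-1}p^{l-i}F_l\right).$$
So $F-T_pF$ determines $F_2,\dots,F_k$ modulo $q/p$. For a prime $p'\mid q/p$, the set $A$ therefore meets at most $p'\#B\lessapprox1$ residue classes modulo $p'$. By~\eqref{eq:fibre} for $p'$ we get $\#A\lessapprox1$, which contradicts~\eqref{eq:full}.
\end{proof}

\section{Proof of Theorem~\ref{thm:all}}
Let $S$ denote the sum and $a$ the leading coefficient of $f$. We may assume that $N$ is large. By Markov's inequality for polynomials,
\begin{equation}\label{eq:markov}
g^{(i)}\ll N^{m-i}\quad\text{on }[M,M+N].
\end{equation}
Since $k>3m$, the leading coefficient of $f/q+g$ is within $q^{-2}$ of $a/q$. Thus~\eqref{eq:weyl} proves the result when $k$ is bounded in terms of $m$. Let $\eta$ be given by Proposition~\ref{prop:large} with $5m$ in place of $m$ and $\eps=1/2$. Put $t=4m+1$ and assume that $k'=k-t\ge1/\eta$.

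We remove $g$ and the small prime factors of $q$ by the $q$-analogue of van der Corput's method~\cite{HB}. Let $q_0$ be the largest divisor of $q$ composed of primes greater than $N^{1/4}$. If $q$ has no such prime factor, let $q_0$ instead be a divisor of $q$ in $(N^{1/4},N^{1/2}]$. In both cases, grouping prime factors greedily gives
$$q/q_0=d_1\cdots d_t,\qquad1\le d_i\le N^{1/2}.$$

Let $H=N^{1/8t}$. We apply van der Corput's inequality $t$ times, shifting by multiples of $d_i$ at the $i$-th step. This gives integers $1\le h_1,\dots,h_t\le H$ such that
$$\left(\frac{|S|}N\right)^{2^t}\ll\frac1H+\frac1N\left|\sum_{n\in I}e\left(\frac{\Delta f(n)}q+\Delta g(n)\right)\right|,$$
where $\Delta$ is the iterated difference with steps $d_1h_1,\dots,d_th_t$ and $I=(M,M+N-\sum_id_ih_i]$. By~\eqref{eq:markov} we have $\Delta g\ll N^{m-3t/8}\le N^{-1/2}$ on $I$. Also $\Delta f=(q/q_0)F$, where $F\in\Z[X]$ has degree $k'$ and leading coefficient $a'=ah_1\cdots h_tk!/k'!$. Hence
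\begin{equation}\label{eq:vdc}
\left(\frac{|S|}N\right)^{2^t}\ll N^{-1/8k}+\frac{|S_0|}N,\qquad S_0=\sum_{n\in I}e_{q_0}(F(n)).
\end{equation}

Suppose first that $q$ has no prime factor greater than $N^{1/4}$. Since $(a',q_0)\ll N^{1/8}$, the least common denominator $q_1$ of the nonconstant coefficients of $F/q_0$ satisfies $N^{1/8}\ll q_1\le N^{1/2}$. By Hua's bound~\cite[Theorem~7.1]{Va}, the sum over any $q_1$ consecutive integers is at most $q_1^{1-1/k'+o(1)}$. Therefore $S_0\ll N^{1-1/9k}$.

Otherwise put $V=\lfloor N^{1/4}/2\rfloor$. Then $1<q_0\le V^{5m}$, all prime factors of $q_0$ exceed $2V$, and $(a',q_0)=1$. If some translate of $F$ had $\|T_xF\|_V\ge2V^{-\eta/k'}$, then Lemma~\ref{lem:dense} in degree $k'$ would give
$$\#\Sigma_{q_0}(V,V^{-\eta})\gg V^{(1-\eta)(k'-1)}.$$
This contradicts Proposition~\ref{prop:large}, since $(1-\eta)(k'-1)>k'/2$. Splitting $I$ into intervals of length at most $V$, we conclude that $S_0\ll N^{1-\eta/4k}$.

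In both cases~\eqref{eq:vdc} gives $S\ll N^{1-\eta/(2^{t+2}k)}$, and $\eta$ and $t$ depend only on $m$.\qed

\end{document}
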